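\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bv}{\mathbf v}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\MM}{\mathfrak M}
\newcommand{\sM}{\mathsf M}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\bA}{\mathbf A}
\newcommand{\bL}{\mathbf L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
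\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\row}{\mathrm{row}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ (#1):}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Euler limit beyond shocks]{Euler limit beyond shocks for the Boltzmann equation and for fluids of Korteweg type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the hard-sphere Boltzmann equation in one space dimension near a global Maxwellian. For data of small total variation that are smooth on the scale of the mean free path, we prove global $BV$ and $L^1$-stability estimates, uniform in the Knudsen number. It follows that the solutions converge, for all time, to the local Maxwellian of the entropy solution of the compressible Euler equations. Every small $BV$ entropy solution arises in this way, with no restriction on the number of shocks or on their interactions. The same proof gives the vanishing viscosity-capillarity limit of the Navier-Stokes-Korteweg equations. The obstacle is that the dissipation neither commutes with the hyperbolic part nor obeys a maximum principle. We overcome it by diagonalizing the linearized flux exactly, as a nonlocal operator in space-time, and by an $L^1$ estimate for heat equations with memory terms of arbitrary sign.
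\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A shock in a real fluid is smoothed by effects that the Euler equations leave out. Besides viscosity these include dispersion, for which the classical model is the capillary stress of Korteweg. In Lagrangian coordinates, the barotropic Navier-Stokes-Korteweg (NSK) system is
\begin{equation}\label{NSK}
v_t-u_x=0,\qquad
u_t+p(v)_x=\e\mu\Big(\frac{u_x}{v}\Big)_x+\e^2\kappa\Big(-\frac{v_{xx}}{v^5}+\frac{5v_x^2}{2v^6}\Big)_x,
\end{equation}
where $p(v)=v^{-\gamma}$, $\gamma>1$ and $\mu,\kappa>0$. Han, Kang, Kim and Lee \cite{HKKL} proved that a weak viscous-dispersive shock of \eqref{NSK} attracts its small perturbations, up to a shift. By scaling, the long-time behavior at $\e=1$ describes the limit $\e\to0$ for Riemann data. Behind such results lies the problem of the limit $\e\to0$ for general data, where infinitely many shocks may form and collide.

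The most basic form of this problem is kinetic, and goes back to Hilbert. Consider the Boltzmann equation for hard spheres with slab symmetry and Knudsen number $\e$:
\begin{equation}\label{Boltz}
\begin{gathered}
F_t+\bv_1F_x=\frac1\e\cQ(F,F),\qquad (t,x,\bv)\in\R_+\times\R\times\R^3,\\
\cQ(F,G)=\int_{\R^3}\int_{\mathbb S^2}|(\bv-\bv_*)\cdot\mathbf n|\big(F(\bv')G(\bv_*')-F(\bv)G(\bv_*)\big)\,d\mathbf n\,d\bv_*.
\end{gathered}
\end{equation}
Here $\bv'=\bv-((\bv-\bv_*)\cdot\mathbf n)\mathbf n$ and $\bv_*'=\bv+\bv_*-\bv'$. All functions of $\bv$ are taken to be invariant under $(\bv_2,\bv_3)\mapsto-(\bv_2,\bv_3)$, so that there is no transverse flow. The conserved moments and their Maxwellian are
\[
W=\Big(\rho,\rho u,\frac\rho2(u^2+3\theta)\Big)=\int\Big(1,\bv_1,\frac{|\bv|^2}2\Big)F\,d\bv,\qquad
\mathcal M[W]=\frac{\rho}{(2\pi\theta)^{3/2}}e^{-|\bv-(u,0,0)|^2/2\theta}.
\]
Formally $F\to\mathcal M[W]$ as $\e\to0$, where $W$ solves the Euler equations
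\begin{equation}\label{Euler}
\rho_t+(\rho u)_x=0,\quad (\rho u)_t+(\rho u^2+\rho\theta)_x=0,\quad
\big(\rho(u^2+3\theta)\big)_t+\big(\rho u(u^2+5\theta)\big)_x=0.
\end{equation}
For data near a constant state and of small total variation, \eqref{Euler} has a global entropy solution, constructed by Glimm \cite{G} and given by a Lipschitz semigroup \cite{Br}. The same holds for \eqref{NSK} with $\e=0$. We call it \emph{the} entropy solution.

The limit from \eqref{Boltz} to \eqref{Euler} was justified for smooth solutions by Nishida \cite{N} and Caflisch \cite{C}. Weak shock profiles were constructed in \cite{CN}, and their stability was studied in \cite{LY}. Yu \cite{Y} obtained the limit for piecewise smooth solutions with weak non-interacting shocks, and Huang, Wang, Wang and Yang \cite{HWWY} for Riemann solutions. These proofs expand around an Euler solution of known structure. To our knowledge, no result covers general $BV$ solutions. Stresses of Korteweg type appear when the Chapman-Enskog expansion is summed \cite{GK}, and Slemrod \cite{S} has argued from this that the limit should fail once shocks have formed.

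The model for a general theorem is the work of Bianchini and Bressan \cite{BB}, who proved uniform $BV$ bounds for the artificial viscosity $\e U_{xx}$. Their method was extended to the Jin-Xin relaxation by Bianchini \cite{Bi}. Haspot and Jana \cite{HJ} treated invertible viscosity matrices that commute with the flux Jacobian, with an application to Korteweg fluids that can be put in this form. Chen, Kang and Vasseur \cite{CKV} reached small $BV$ solutions from the barotropic Navier-Stokes equations by relative entropy, without uniform $BV$ bounds. For NSK with capillarity tied to viscosity, Eun, Kang and Kim \cite{EKK} handled the limit for one shock and left the $BV$ case open.

Our aim is to prove uniform $BV$ bounds for \eqref{Boltz} and to deduce the Euler limit. Let $W_*=(1,0,\frac32)$ and $\mm=\mathcal M[W_*]$. Write $F=\mm+\mm^{1/2}f$, and let $L^2_k$ be the space with norm $|f|_k^2=\int\la\bv\ra^k|f|^2\,d\bv$.

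\begin{theorem}\label{thm:B}
There exist an integer $s$ and constants $\delta_0,C_0>0$ with the following properties. Let $\e>0$, and let $F_0^\e=\mm+\mm^{1/2}f_0^\e\ge0$ satisfy
\begin{equation}\label{data}
\sup_x|f_0^\e|_3+\sum_{k=1}^s\e^{k-1}\int_\R|\pa_x^kf_0^\e|_3\,dx\le\delta\le\delta_0.
\end{equation}
\begin{enumerate}
\item Equation \eqref{Boltz} has a unique solution with this datum and $f^\e\in C([0,\infty);L^\infty(\R;L^2_1))$. It satisfies $F^\e\ge0$ and
\begin{equation}\label{BV}
\sup_x|f^\e(t,x)|_1+\int_\R|f^\e_x(t,x)|_1\,dx\le C_0\delta,\qquad t\ge0.
\end{equation}
\item Any two such solutions satisfy
\begin{equation}\label{stab}
\int_\R|f^\e-\hat f^\e|_1(t,x)\,dx\le C_0\sum_{k=0}^s\e^k\int_\R|\pa_x^k(f_0^\e-\hat f_0^\e)|_3\,dx,\qquad t\ge0.
\end{equation}
\item Suppose that the moments of $F_0^\e$ converge to $W_0$ in $L^1_{\rm loc}$ as $\e\to0$, and let $W$ be the entropy solution of \eqref{Euler} with datum $W_0$. Then the moments $W^\e$ of $F^\e$ converge to $W$ in $C([0,\tau];L^1_{\rm loc})$ for every $\tau$, and
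\[
\mm^{-1/2}\big(F^\e-\mathcal M[W]\big)\to0\quad\text{in }L^1_{\rm loc}([0,\infty)\times\R;L^2_1).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
If $f_0:\R\to L^2_3$ has small supremum and small total variation, its mollification at scale $\e$ satisfies \eqref{data}. Taking $F_0=\mathcal M[W_0]$, we see that \emph{every small $BV$ entropy solution of \eqref{Euler} near $W_*$ is a global-in-time limit of solutions of the Boltzmann equation}. The data need not be in local equilibrium, and they need not contain shock profiles.
\end{remark}

The proof applies without change to \eqref{NSK}, for every ratio of capillarity to viscosity.

\begin{theorem}\label{thm:K}
Fix $\mu,\kappa,v_*>0$ and $u_*\in\R$. There exist $s,\delta_0,C_0$ such that, if $f_0^\e=(v_0^\e-v_*,u_0^\e-u_*)$ satisfies \eqref{data} with Euclidean norms, then \eqref{NSK} has a global classical solution, and $f^\e=(v^\e-v_*,u^\e-u_*)$ satisfies \eqref{BV} and \eqref{stab}. If the data converge in $L^1_{\rm loc}$ as $\e\to0$, the solutions converge in $C([0,\tau];L^1_{\rm loc})$, for every $\tau$, to the entropy solution of \eqref{NSK} with $\e=0$.
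\end{theorem}

We also obtain the long-time behavior for arbitrary nearby far-field states.

\begin{corollary}\label{cor}
Consider a solution from Theorem \ref{thm:B} or \ref{thm:K} with $\e=1$.
\begin{enumerate}
\item As $t\to\infty$, its conserved variables at $(t,tx)$ converge in $L^1_{\rm loc}(dx)$ to the Riemann solution, at time $1$, determined by the far-field states.
\item If $t_k\to\infty$ and $x_k\in\R$ are arbitrary, a subsequence of $f(t_k+\cdot,x_k+\cdot)$ converges locally uniformly to a traveling wave solution, possibly constant.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not obtain a rate of convergence, and we do not treat unmollified jumps in the data. Hard spheres are used because their collision frequency dominates $|\bv_1|$, which permits exponential weights in $x$. Corollary \ref{cor} does not contain the theorem of \cite{HKKL}, where the perturbation need not have finite variation.
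\end{remark}

The proof has two new ingredients. First, up to an initial layer, we write the equation for the conserved variables as $-U_t=\bA U_x$. Here $\bA$ is a bounded operator on functions of $(t,x)$, which depends on the solution and is close to a constant matrix with distinct eigenvalues. Its Riesz projections diagonalize it exactly. This replaces the center manifold decomposition of \cite{BB}, and all the resulting source terms are controlled by the exterior product $f_t\wedge f_x$, which vanishes on traveling waves. Second, the scalar equations so obtained have kernels that change sign. We show that the dissipation of a length functional absorbs the negative part of these kernels.

The length and area functionals come from \cite{BB}, and the transversal interaction potential from \cite{G}. We also use the macro-micro decomposition of \cite{LY} and the exponential conjugation of Combes and Thomas \cite{CT}. The damping of low modes in Section \ref{ss:damp} is similar to the nudging of \cite{AOT}.

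Section \ref{sec:prelim} puts both equations in a common form and fixes the function spaces. In Section \ref{sec:apriori} we state the a priori estimate and derive the main results from it. Its proof occupies the remaining sections: Section \ref{sec:heat} gives the scalar $L^1$ estimate, Section \ref{sec:dec} the decomposition into scalar waves, and Section \ref{sec:int} the interaction estimates. Two lemmas on symbols are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

The estimates \eqref{data}--\eqref{stab} are invariant under $(t,x)\mapsto(t/\e,x/\e)$. We therefore take $\e=1$, except in Section \ref{ss:limit}.

\subsection{The collision operator}
In terms of $f$, equation \eqref{Boltz} is
\[
f_t+\bv_1f_x+Lf=\Gamma(f,f),
\]
where $\Gamma(f,g)=\mm^{-1/2}\cQ(\mm^{1/2}f,\mm^{1/2}g)$ and $Lf=-\Gamma(\mm^{1/2},f)-\Gamma(f,\mm^{1/2})$. Let $\Gamma^\pm$ be the gain and loss parts of $\Gamma$. Let $\Pi$ be the orthogonal projection in $L^2_0$ onto the span of $(1,\bv_1,|\bv|^2)\mm^{1/2}$.

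The following facts are classical \cite[Chapters 3 and 7]{CIP}. The operator $L$ is symmetric, $L\Pi=0$, $\Pi\Gamma(f,f)=0$, the map $f\mapsto\Gamma^+(\mm^{1/2},f)+\Gamma^+(f,\mm^{1/2})$ is bounded on $L^2_0$, and
\begin{equation}\label{coer}
\la Lf,f\ra\ge c_L|f-\Pi f|_1^2,\qquad c_L>0.
\end{equation}
We also have
\begin{equation}\label{bil}
|\Gamma^\pm(f,g)|_{k-2}\le C|f|_k|g|_k,\qquad k=1,3.
\end{equation}
For $k=1$ this follows by duality, the Cauchy-Schwarz inequality in $(\bv,\bv_*,\mathbf n)$ and the exchange of pre- and post-collisional velocities. The case $k=3$ then follows from $\la\bv\ra\le\la\bv'\ra\la\bv_*'\ra$.

\subsection{Augmented system and a common form}
Both equations can be written as
\begin{equation}\label{abs}
\sM f:=M_0f_t+M_1f_x+Lf=\cN(f).
\end{equation}
Here $M_0,M_1,L:\cH\to\cG$ are bounded operators between real Hilbert spaces. The map $\cN$ is smooth with bounded derivatives near $0$, takes values in a closed subspace $\cG_0\subset\cG$, and satisfies $\cN(0)=0$, $\cN'(0)=0$.

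For \eqref{Boltz} we take $\cH=L^2_1$, $\cG=L^2_{-1}$ and $\cG_0=\ker\Pi$. For \eqref{NSK} we enlarge the unknown to $f=(v-v_*,u-u_*,w_1,w_2,w_3,w_4)\in\R^6$ and use the equations
\begin{equation}\label{aug}
\begin{gathered}
v_t-u_x=0,\quad u_t+w_{4x}=0,\quad w_1-v_x=0,\quad w_2-w_{1x}=0,\quad w_3-u_x=0,\\
w_4=p(v)-p(v_*)-\frac{\mu w_3}v+\frac{\kappa w_2}{v^5}-\frac{5\kappa w_1^2}{2v^6}.
\end{gathered}
\end{equation}
Then $\cH=\cG=\R^6$, and $\cG_0$ is the last coordinate axis.

Let $\sM(\lambda,\xi)=\lambda M_0+i\xi M_1+L$ and $\Omega_\eta=\{(\lambda,\xi)\in\mathbb C^2:\Re\lambda>-\eta,\ |\Im\xi|<\eta\}$. The a priori estimate uses only the following properties, which are verified in Appendix \ref{app:H}.

\begin{lemma}\label{lem:H}
For both systems there exist $\eta_0>0$ and an integer $k_0$ such that the following hold.
\begin{enumerate}
\item[(H1)] There are bounded maps $\sfp:\cG\to\R^n$ and $\iota:\R^n\to\cG$ with $\sfp\iota=I$, $\sfp L=0$ and $\sfp\cG_0=0$. We put $\pi=\sfp M_0$ and $\sfq=\sfp M_1$, so that $U=\pi f$ obeys $U_t+\sfq f_x=0$.
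\item[(H2)] On $\Omega_{\eta_0}$, the problem $\pi f=U$, $(I-\iota\sfp)(\sM f-g)=0$ has a unique solution $f=\cC U+\cS g$, where $\cC,\cS$ are holomorphic and $O(\la\xi\ra^{k_0})$. Moreover,
\[
\cA:=\sfq\,\cC=A-i\xi B(\lambda,\xi),
\]
where $A=\operatorname{diag}(a_1,\dots,a_n)$ has distinct real entries, $B$ is holomorphic, and $d_i:=B_{ii}(0,0)>0$.
\item[(H3)] The matrix $\lambda+i\xi\cA$ is invertible for $\Re\lambda\ge0$ and real $\xi\ne0$. On the part of $\Omega_{\eta_0}$ where $|\Re\xi|$ is large, $\sM$ is invertible, $\sM^{-1}=O(|\xi|^{k_0})$, and $\sM^{-1}|_{\cG_0}$ is uniformly bounded.
\end{enumerate}
\end{lemma}

By (H1) and (H2), for any scalar $\chi$,
\begin{equation}\label{schur}
(\sM+\chi\iota\pi)f=g\iff f=\cC U+\cS g,\quad(\lambda+\chi+i\xi\cA)U=\sfp g-i\xi\sfq\cS g.
\end{equation}
In particular, there is $\gamma_0>0$ such that on $\{\Re\lambda>\gamma_0-\eta_0,\ |\Im\xi|<\eta_0\}$ the inverse $\sM^{-1}$ exists, is $O(\la\xi\ra^{k_0})$, and is uniformly bounded on $\cG_0$.

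\subsection{The damped resolvent}\label{ss:damp}
For large parameters $\ell_0$ and $\ell$, define
\begin{gather*}
\chi=\ell^{-2}e^{-\ell^2\xi^2},\qquad R=(\sM+\chi\iota\pi)^{-1},\qquad S=R|_{\cG_0},\qquad \varphi=\chi(\lambda+\chi+i\xi\cA)^{-1},\\
A^\sharp=A-\frac{i\xi\operatorname{diag}(d_i)}{1+\ell_0^2\xi^2},\qquad \bA_0=A^\sharp+(\cA-A^\sharp)\varphi.
\end{gather*}
Note that $R\iota\chi=\cC\varphi$ by \eqref{schur}.

\begin{lemma}\label{lem:symb}
For every small $\varsigma>0$ there exist $\ell_0,\ell$ and $0<\eta<\min(\eta_0,\frac12)$ such that these symbols are holomorphic on $\Omega_\eta$, and there:
\begin{enumerate}
\item $R=O(\la\xi\ra^{k_1})$ with $k_1=3k_0+1$, $S$ is bounded, and $(1+|\lambda|)\la\xi\ra^k|\varphi|$ is bounded for every $k$;
\item $|\bA_0-A|\le\varsigma$, and the eigenvalues of $\bA_0$ are
\[
J_i^0=a_i-\frac{i\xi\,n_i(\lambda,\xi)}{1+\xi^2},
\]
where $n_i$ is bounded and holomorphic, $\inf\Re n_i>0$ and $n_i(0,0)=d_i$.
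\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app:symb}. We fix these parameters for a number $\varsigma$ that depends only on $A$ and is specified in Section \ref{ss:diag}.

\subsection{Spaces and operators}\label{ss:spaces}
Fix an integer $T\ge0$ and let $\Sigma=(-\infty,T)\times\R$, with points $X=(t,x)$. Solutions and sources vanish for $t<-1$. No constant below depends on $T$ unless we say so.

The letter $Q$ denotes a unit square in $[-1,T]\times\R$ with integer vertices and center $X_Q=(t_Q,x_Q)$. We set
\[
\|w\|_Q=\|w\|_{L^2(Q)},\qquad \tn{w}_Q=\|w\|_Q+\|w_t\|_Q+\|w_x\|_Q+\|w_{tx}\|_Q,
\]
with weak derivatives taken on $\Sigma$. The second norm controls the $C^{1/2}(Q)$ norm and satisfies $\tn{w\hat w}_Q\le C\tn{w}_Q\tn{\hat w}_Q$. Let
\[
\|w\|_{\ell^1}=\sum_Q\|w\|_Q,\qquad \|w\|_{\ell^\infty}=\sup_Q\|w\|_Q,\qquad \|w\|_\row=\sup_t\sum_{t_Q=t}\|w\|_Q,
\]
and similarly for $\tn{\cdot}$. Thus $\sup_t\|w(t)\|_{L^1}\le C\tn{w}_\row$. For sources we use $\tn{h}^+=\sum_{k\le k_1}\tn{\pa_x^kh}$, with any of these subscripts.

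Let $\mathfrak B_\eta$ be the algebra of operators on $L^2((-1,T)\times\R)$, with values in the relevant Hilbert spaces, for which
\[
\|K\|_\eta:=\sup_{\zeta\in\R^2,\ |\zeta|<\eta}\|e^{\zeta\cdot X}Ke^{-\zeta\cdot X}\|_{L^2\to L^2}<\infty.
\]
Choosing $\zeta$ along $X_Q-X_{Q'}$ gives
\begin{equation}\label{cell}
\|Kw\|_Q\le C\|K\|_\eta\sum_{Q'}e^{-\eta|X_Q-X_{Q'}|}\|w\|_{Q'}.
\end{equation}
Hence $K$ is bounded in $L^2$, $\ell^1$, $\ell^\infty$ and the row norm. This remains true, uniformly, with any weight whose logarithm is $\frac\eta2$-Lipschitz.

A bounded holomorphic symbol on $\Omega_\eta$ defines a causal Fourier-Laplace multiplier, denoted by the same letter. By Plancherel's theorem its norm in $\mathfrak B_\eta$ is at most the supremum of the symbol. Multipliers commute with derivatives, so they also satisfy \eqref{cell} for $\tn{\cdot}_Q$. A symbol that is $O(\la\xi\ra^k)$ costs $k$ derivatives in $x$.

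Finally, put $\omega_Q(X)=e^{-\eta|X-X_Q|/4}$ and $\|w\|_{(Q)}=\|\omega_Qw\|_{L^2(\Sigma)}$. For functions on $\Sigma\times\Sigma$ we use the same notation with the weight $\omega_Q(X)\omega_Q(X')$. We write
\[
(w\otimes\hat w)(X,X')=w(X)\otimes\hat w(X'),\qquad w\wedge\hat w=w\otimes\hat w-\hat w\otimes w.
\]
An operator that is bounded for $\|\cdot\|_{(Q)}$ is also bounded when it acts on one of the two variables.

\section{A priori estimate and proof of the main results}\label{sec:apriori}

\subsection{The forced problem}
We replace the initial datum by a source $h$ supported in $-1\le t\le0$:
\begin{equation}\label{forced}
\sM f=\cN(f)+h\quad\text{in }\Sigma,\qquad f=0\quad\text{for }t<-1.
\end{equation}
For \eqref{Boltz}, let $f_1=-\bv_1f_{0x}-Lf_0+\Gamma(f_0,f_0)$ and $f^a=\phi(t)(f_0+tf_1)$, where $\phi$ is smooth, $\phi=0$ for $t\le-\frac23$ and $\phi=1$ for $t\ge-\frac13$. For \eqref{NSK}, define the first two components of $f^a$ in the same way, with $f_1$ the time derivative prescribed by the equation, and the others by \eqref{aug}. Put
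\[
h=\mathbf 1_{t<0}\big(\sM f^a-\cN(f^a)\big),\qquad \delta_h=\tn{h}^+_{\ell^\infty}+\tn{h_x}^+_{\ell^1}.
\]
The bracket vanishes at $t=0$, so $h$ is Lipschitz in time. If $s$ is large, \eqref{bil} and the inequality $\sum_j\sup_{[j,j+1]}|w|\le\|w\|_{W^{1,1}}$ give $\delta_h\le C\delta$. They also bound $\tn{h-\hat h}^+_{\ell^1}$ by a multiple of the right side of \eqref{stab}.

Let $f,\hat f$ solve \eqref{forced} with sources $h,\hat h$, and be small in $L^\infty(\Sigma;\cH)$. Applying $\sM^{-1}$ to the difference of the equations and absorbing the nonlinear term, we get for every $x_0$
\begin{equation}\label{uniq}
\|e^{-\gamma_0t-\eta|x-x_0|/2}(f-\hat f)\|_{L^2}\le C\sum_{k\le k_1}\|e^{-\eta|x-x_0|/2}\pa_x^k(h-\hat h)\|_{L^2}.
\end{equation}
So a small solution of \eqref{forced} equals $f^a$ for $t\le0$, and it solves the Cauchy problem for $t\ge0$. Any other solution of the Cauchy problem in $C([0,T];L^\infty(\R;\cH))$, extended by $f^a$, agrees with it as long as it is small, and hence always.

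\subsection{A priori estimate}
Let $\cY$ be the Banach space with norm $\tn{f}_{\ell^\infty}+\tn{f_x}_{\ell^1}$. We measure the total amount of wave interaction by
\[
\cI(f)=\sum_Q\|f_t\wedge f_x\|_{(Q)},
\]
which is finite and continuous on $\cY$. The linearized equation is
\begin{equation}\label{lin}
\sM Y=bY+g,\qquad b:=\cN'(f),
\end{equation}
where $g$ is supported in $-1\le t\le0$.

\begin{proposition}\label{prop:apriori}
There exists $C_1$ such that the following holds for all sufficiently small $\beta>0$, independently of $T$. Suppose that $f\in\cY$ solves \eqref{forced}, that $\delta_h\le\beta$, and that
\begin{equation}\label{boot}
\tn{f}_{\ell^\infty}+\tn{f_x}_\row+\cI(f)\le\beta.
\end{equation}
Then
\begin{equation}\label{apriori}
\tn{f}_{\ell^\infty}+\tn{f_x}_\row\le C_1\delta_h,\qquad\cI(f)\le C_1\delta_h^2,
\end{equation}
and
\begin{equation}\label{ft}
f_t=f^{(1)}+f^{(2)},\qquad\|f^{(1)}\|_\row\le C_1\delta_h,\qquad\|f^{(2)}\|_Q\le C_1\delta_he^{-\eta t_Q/2}.
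\end{equation}
Moreover, every solution of \eqref{lin} with $\tn{Y}_{\ell^1}<\infty$ satisfies
\begin{equation}\label{linest}
\tn{Y}_\row\le C_1\tn{g}^+_{\ell^1}.
\end{equation}
\end{proposition}

\subsection{Global existence and stability}
Write \eqref{forced} as $f=\sM^{-1}\cN(f)+\sM^{-1}h$. The right side is a smooth function of $f\in\cY$ where $\tn{f}_{\ell^\infty}$ is small. Under \eqref{boot}, its derivative $\sM^{-1}b$ has norm at most $C\beta\le\frac12$ for the equivalent norm
\[
\tn{e^{-\gamma_0t}Y}_{\ell^\infty}+(T+1)^{-1}\tn{e^{-\gamma_0t}Y_x}_{\ell^1}.
\]

Let $h_\sigma$, $0\le\sigma\le1$, be a segment of sources in the ball $\delta_h\le\delta_1$. Suppose that there is a solution satisfying \eqref{boot} at $\sigma=0$. By the implicit function theorem it continues in $\sigma$, with speed in $\cY$ bounded in terms of $T$, as long as \eqref{boot} holds. If $\delta_1$ is small, \eqref{apriori} improves \eqref{boot} to $\beta/2$. Hence the solution continues up to $\sigma=1$.

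Starting from $h_0=0$, we obtain a solution for every small source and every $T$. By \eqref{uniq} these fit together into a global solution, and \eqref{apriori} gives \eqref{BV}. Since $f$ and $f_x$ are continuous, the NSK solution is classical. Next let $\tn{h_1-h_0}^+_{\ell^1}<\infty$. Then
\[
Y=\pa_\sigma f=(I-\sM^{-1}b)^{-1}\sM^{-1}(h_1-h_0)
\]
has $\tn{Y}_{\ell^1}<\infty$ and solves \eqref{lin} with $g=h_1-h_0$. Integrating \eqref{linest} in $\sigma$ gives \eqref{stab}.

It remains to check that $F\ge0$. Let $w=\mm^{-1/2}\max(-F,0)\le|f|$. Since $f$ is small, the collision frequency $2\pi\int|\bv-\bv_*|F(\bv_*)\,d\bv_*$ is at least $c_0\la\bv\ra$ for some $c_0>0$. With $\tilde f=\mm^{1/2}+|f|$ we therefore have
\[
w_t+\bv_1w_x+c_0\la\bv\ra w\le\Gamma^+(\tilde f,w)+\Gamma^+(w,\tilde f).
\]
The pairing of the right side with $w$ is at most $C|w|_0^2+C\delta|w|_1^2$. We multiply by $e^{-c_0|x|}w$, integrate, and conclude from Gr\"onwall's inequality that $w=0$.

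\subsection{The Euler limit}\label{ss:limit}
We use the following theorem of Bressan and Guerra \cite[Theorem 1.1]{BG}. Consider a strictly hyperbolic system with a strictly convex entropy, each field of which is genuinely nonlinear or linearly degenerate. The domain of its semigroup contains all $L^1$ perturbations of the reference state with small total variation. \emph{Every weak solution that is $L^1$-continuous in time, takes values in this domain and satisfies the entropy inequality is a semigroup trajectory.} Both of our limit systems satisfy these hypotheses. For non-integrable data, the entropy solution is defined by truncation and finite speed of propagation.

\step{Compactness} By \eqref{BV} and the conservation laws, $W^\e$ has total variation $O(\delta)$ and is Lipschitz in time in $L^1$, uniformly in $\e$. By Helly's theorem, a subsequence converges in $C([0,\tau];L^1_{\rm loc})$, for every $\tau$, to some $\overline W$ with the same bounds.

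\step{Local equilibrium} Let $\mathfrak f^\e=\mm^{-1/2}(\mathcal M[W^\e]-\mm)$. Then $|\mathfrak f^\e|_1\le C\delta$, $L\mathfrak f^\e=\Gamma(\mathfrak f^\e,\mathfrak f^\e)$ and $\Pi(f^\e-\mathfrak f^\e)=0$. Hence \eqref{coer}, \eqref{bil} and the equation give
\[
|f^\e-\mathfrak f^\e|_1\le C\e\big(|f^\e_t|_1+|f^\e_x|_1\big).
\]
After rescaling \eqref{apriori} and \eqref{ft}, we find for $\tau,r\ge\e$
\[
\int_0^\tau\!\!\int_{-r}^r|f^\e-\mathfrak f^\e|_1\,dx\,dt\le C\delta\e(\tau+r).
\]
Thus $F^\e\to\mathcal M[\overline W]$ in the sense of Theorem \ref{thm:B}, and $\overline W$ is a weak solution of \eqref{Euler}.

\step{Entropy inequality} For fixed $\e$ and $0<\varkappa<1$, let $G=F^\e+\varkappa\mm$. Then $|\mm^{1/2}\log G|_1\le C(1+|\log\varkappa|)$, so the integrals in Boltzmann's inequality $\int\cQ(G,G)\log G\,d\bv\le0$ converge absolutely by \eqref{bil}. Since $\cQ(F^\e,F^\e)=\cQ(G,G)+\varkappa\mm^{1/2}Lf^\e$, we get
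\[
\pa_t\int G\log G\,d\bv+\pa_x\int\bv_1G\log G\,d\bv\le C\e^{-1}\varkappa(1+|\log\varkappa|).
\]
Because $|G\log G|\le C(G^{1/2}+G^2)$, both integrals are continuous functions of $\mm^{-1/2}G\in L^2_1$, bounded on bounded sets. We let $\varkappa\to0$ and then $\e\to0$. This gives the entropy inequality for $\overline W$ with the strictly convex entropy $\rho\log(\rho\theta^{-3/2})$.

\step{Identification} If the $f_0^\e$ are supported in a fixed interval, the theorem quoted above shows that $\overline W=W$. In general, multiply $f_0^\e$ by a smooth cutoff with values in $[0,1]$ that equals $1$ on $[-r,r]$, where $r\ge1\ge\e$. This preserves $F_0^\e\ge0$ and changes $\delta$ by at most a fixed factor. By \eqref{uniq}, the two solutions differ in $L^2([0,\tau]\times[-\frac r2,\frac r2])$ by $O(e^{(\gamma_0\tau-\eta r/4)/\e})$, which tends to zero if $r>4\gamma_0\tau/\eta$. So again $\overline W=W$, and the whole family converges. This proves Theorem \ref{thm:B}.

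\step{The NSK system} With $k=\kappa v^{-5}$, solutions of \eqref{NSK} satisfy
\begin{multline*}
\pa_t\Big(\frac{u^2}2+\frac{v^{1-\gamma}}{\gamma-1}+\frac{\e^2kv_x^2}2\Big)\\
+\pa_x\Big(up-\frac{\e\mu uu_x}v+\e^2u\big(kv_{xx}+\tfrac12k'v_x^2\big)-\e^2kv_xu_x\Big)=-\frac{\e\mu u_x^2}v.
\end{multline*}
By \eqref{apriori}, the functions $\e v_x$, $\e u_x$ and $\e^2v_{xx}$ are bounded, and are $O(\e)$ in $L^1(\R)$. Every limit is therefore a weak solution satisfying the entropy inequality. Compactness and identification are as above, and Theorem \ref{thm:K} follows.

\subsection{Long-time behavior}
Part (1) of Corollary \ref{cor} is the Euler limit for the family $f(t/\e,x/\e)$.

For part (2), let $f_k$ be the translates. They are bounded in $\tn{\cdot}_{\ell^\infty}$, so along a subsequence $\pi f_k$ converges locally uniformly. Adding $\chi\iota\pi f$ to both sides of \eqref{forced} gives
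\begin{equation}\label{slave}
f=S\cN(f)+\cC\varphi\,\pi f+Rh.
\end{equation}
Since $S\cN$ is a contraction and $Rh$ decays in time, the $f_k$ form a Cauchy sequence for the norm $\sup_Qe^{-\eta|X_Q|/2}\tn{\cdot}_Q$, where $Q$ now runs over the whole plane. The limit $f_\infty$ solves \eqref{abs}.

The bound on $\cI(f)$ is uniform in $T$, so $\|f_t\wedge f_x\|_{(Q)}\to0$ as $t_Q\to\infty$, uniformly in $x_Q$. This quantity dominates $\min_{|e|=1}\|\pa_ef\|_{(Q)}^2$, where $\pa_e=e\cdot(\pa_t,\pa_x)$. Hence $\pa_ef_\infty=0$ for some unit vector $e$. If $e\ne(0,\pm1)$, then $f_\infty$ is a traveling wave. Otherwise $\pi f_\infty$ is constant by the conservation law, and \eqref{slave} shows that $f_\infty$ is constant. \qed

\section{Estimate on a heat equation with memory}\label{sec:heat}

This section is independent of the preceding ones. Let $0<c\le1$ and $\Sigma=(-\infty,T)\times\R$, where $T$ is any real number. We call $w\ge0$ \emph{slowly varying} if $w(X')\le e^{c|X-X'|}w(X)$ for all $X,X'\in\Sigma$. Let $\cK$ be an integral operator on $\Sigma$ whose real kernel satisfies
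\begin{equation}\label{kernel}
|k(X,X')|+|\pa_xk(X,X')|\le\nu e^{-4c|X-X'|}.
\end{equation}

Consider $Z=(z,y)$, where $z$ and $y$ both take values in $\R$ or both in $\R^2$. Assume that $Z$ is integrable and vanishes for large negative $t$, and that $Z,Z_t,Z_x,Z_{xx}$ are bounded and continuous. We call $Z$ a \emph{wave with source $g$} if $g$ is slowly varying and integrable, and
\begin{equation}\label{wave}
|Z_t-Z_{xx}+\pa_x\cK Z|+|z_t+y_x|+|y+z_x-\cK z|\le g.
\end{equation}
Thus $y$ is the flux of $z$, and it solves the same equation as $z$.

Let $m(t)=\mathbf 1_{t>0}\min(1,(2-t)_+)$. Let $H$ and $H_1$ be the kernels obtained by multiplying $(4\pi t)^{-1/2}e^{-x^2/4t}$ by $\mathbf 1_{[1,2]}(t)$ and by $m(t)$, respectively. As convolution operators they satisfy $(\pa_t-\pa_x^2)H_1=I-H$. Define
\[
r=|Z|,\qquad r^*(X)=\sup_{X'\in\Sigma}e^{-c|X-X'|}r(X'),\qquad\varrho=H_1r,\qquad N(t)=\int_\R\varrho\,dx.
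\]
The function $r^*$ is slowly varying, and $N$ is a time average of the length functional of \cite{BB}.

\subsection{The length estimate}

\begin{lemma}\label{lem:length}
There exist $\nu_0,C>0$, depending only on $c$, such that if $\nu\le\nu_0$, then for every wave there is a slowly varying function $\dd$ with the following properties.
\begin{enumerate}
\item[(a)] $r^*\le2(|z|-|y|)+C\dd$ and $C^{-1}\varrho\le r^*\le C(\varrho+\dd)$.
\item[(b)] For $\omega\equiv1$, and for $\omega(t)=e^{-c|t-t_0|/2}$ with any $t_0$,
\[
\int_{-\infty}^T\omega N'\,dt+\frac1C\int_\Sigma\omega\dd\le C\int_\Sigma\omega g.
\]
\item[(c)] $\varrho_t+j_x=\mathfrak e$, where $|j|\le Cr^*$ and
\[
\|\mathfrak e\|_{L^1(\Sigma)}+\|\dd\|_{L^1(\Sigma)}+\sup_t\|r^*(t)\|_{L^1(\R)}+\sup_\Sigma r^*\le C\|g\|_{L^1(\Sigma)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Z=r\theta$, where $\theta=(\theta_z,\theta_y)$ is a unit vector, taken to be a fixed one where $r=0$. A prime on $r,z,\theta,q,\psi$ will denote evaluation at $X'$. Set
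\begin{gather*}
\Delta(X,X')=\tfrac12|\theta-\theta'|^2=1-\theta\cdot\theta',\qquad \MM w(X)=\int_\Sigma e^{-4c|X-X'|}w(X')\,dX',\\
D(X)=\int_\Sigma H(X-X')r'\Delta\,dX',\qquad\widetilde D(X)=\int_\Sigma e^{-4c|X-X'|}r'\Delta\,dX'.
\end{gather*}
Fix $\omega$ as in (b) and write $\la w\ra=\int_\Sigma\omega w$. For $w\ge0$ we have $\la\MM w\ra\le C\la w\ra$, and $\MM w\le Cw$ if $w$ is slowly varying. All the integrals below are finite because $r\in L^1$.

\step{Step 1, balance of length} Applying $H_1$ to the equation for $Z$ gives
\begin{equation}\label{duh}
Z=HZ+EZ+O(g),\qquad E=-\pa_xH_1\cK.
\end{equation}
The kernels $H_1$ and $\pa_xH_1$ are integrable against any exponential weight. So the kernels of $E$ and $\pa_xE$ are bounded by $C\nu e^{-4c|X-X'|}$, and the $x$-derivative of the remainder in \eqref{duh} is also $O(g)$. The scalar product of \eqref{duh} with $\theta$ is
\[
r=Hr-D+Er+O(\nu\widetilde D+g).
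\]
Equivalently,
\begin{equation}\label{bal}
\varrho_t+j_x=\mathfrak e=-D+O(\nu\widetilde D+g),\qquad j=-\varrho_x+H_1\cK r.
\end{equation}
Clearly $\varrho+|j|\le Cr^*$. The rest of the proof shows that $D$ controls $\widetilde D$.

\step{Step 2, Harnack inequality with a defect} Let $0<\vartheta<1$, assume $\nu\le\vartheta$, and define
\[
q=(|\theta_y|-\vartheta)_+,\qquad\dd(X)=g(X)+\int_\Sigma e^{-c|X-X'|}r'q'^2\,dX'.
\]
Then $\dd$ is slowly varying and $\la\dd\ra\le C\la g+rq^2\ra$. From \eqref{duh} and \eqref{wave},
\[
|y|+|y_x|\le C\MM|y|+Cg,\qquad|z_x|\le|y|+\nu\MM r+g,\qquad|z_t|\le|y_x|+g.
\]
Since $|y|\le r(\vartheta+q)\le2\vartheta r+\vartheta^{-1}rq^2$, we obtain
\[
|y|+|z_t|+|z_x|\le C(\vartheta r^*+\vartheta^{-1}\dd),
\]
with $C$ independent of $\vartheta$. The right side is slowly varying. Integrating along the segment from $X$ to $X'$ gives
\[
r(X')\le|z(X)|+Ce^{c|X-X'|}(\vartheta r^*+\vartheta^{-1}\dd)(X).
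\]
Hence $r^*\le|z|-|y|+C\vartheta r^*+C\vartheta^{-1}\dd$. We fix $\vartheta$ with $C\vartheta\le\frac12$, which proves the first inequality in (a). By slow variation,
\begin{equation}\label{har}
r^*(X)\le C\big(r(X'')+\dd(X)\big)\qquad\text{if }|X-X''|\le3.
\end{equation}
Integrating this against $H_1(X-X'')$ completes the proof of (a).

\step{Step 3, Poincar\'e inequality} Let $X,\hat X\in\Sigma$ with $|X-\hat X|\le\frac14$. On the rectangle where $\frac54\le t-t''\le\frac74$ and $|x-x''|\le1$, both $H(X-X'')$ and $H(\hat X-X'')$ are bounded below. We use \eqref{har}, $\Delta\le2$ and $\Delta(X,\hat X)\le2\Delta(X,X'')+2\Delta(\hat X,X'')$, and average over this rectangle:
\[
r^*(X)\Delta(X,\hat X)\le C\big(D(X)+D(\hat X)+\dd(X)\big).
\]
Now let $X',X'+\zeta\in\Sigma$, $l=\lceil4|\zeta|\rceil$ and $X_k=X'+k\zeta/l$. Then
\[
r'\Delta(X',X'+\zeta)\le le^{c|\zeta|}\sum_{k=0}^{l-1}r^*(X_k)\Delta(X_k,X_{k+1})\le Cle^{c|\zeta|}\sum_{k=0}^l(D+\dd)(X_k).
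\]
Multiply by $e^{-4c|\zeta|}\omega(X'+\zeta)\le e^{-3c|\zeta|}\omega(X_k)$ and integrate, first in $X'$ and then in $\zeta$. This gives
\begin{equation}\label{poin}
\la\widetilde D\ra\le C\la D+\dd\ra\le C\la D+g+rq^2\ra.
\end{equation}

\step{Step 4, Hardy inequality} Let $\psi=q^2\theta_y/|\theta_y|$, with $\psi=0$ where $q=0$. Then $\psi\cdot y\ge\vartheta rq^2$. By \eqref{duh} and \eqref{wave}, $y=-\pa_xHz+O(\nu\MM r+g)$. Therefore
\[
\vartheta rq^2\le-\pa_xH(\psi\cdot z)+\int_\Sigma|\pa_xH(X-X')|\,r'|\psi-\psi'|\,dX'+C\nu q^2\MM r+Cg.
\]
The first term on the right has zero integral in $x$. As a function of $\theta_y$, the map $\psi$ has derivative bounded by $3q$, and $q$ is $1$-Lipschitz. So for $0<\nu_1,\nu_2<1$,
\[
|\psi-\psi'|\le\nu_1q'^2+C\nu_1^{-1}\Delta,\qquad q^2\le2q'^2+4\Delta,\qquad|\pa_xH|\le C_{\nu_2}H+\nu_2e^{-4c|X|}.
\]
The last inequality holds because $|\pa_xH|\le|x|H$ and $H$ has Gaussian tails. It follows that
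\[
\vartheta\la rq^2\ra\le C(\nu_1+\nu)\la rq^2\ra+C(\nu_2/\nu_1+\nu)\la\widetilde D\ra+C_{\nu_1,\nu_2}\la D+g\ra.
\]

\step{Step 5, conclusion} Insert \eqref{poin}, and choose first $\nu_1$, then $\nu_2$, then $\nu_0$ small. We get
\[
\la rq^2+\widetilde D+\dd\ra\le C\la D+g\ra,
\]
with $C$ independent of $\nu\le\nu_0$. After decreasing $\nu_0$, \eqref{bal} yields
\[
\int\omega N'\,dt+\tfrac12\la D\ra\le C\la g\ra.
\]
This proves (b). For $\omega\equiv1$ the first term is nonnegative, which gives the bounds on $\mathfrak e$ and $\dd$ in (c). Finally $N(t)\le\|\mathfrak e\|_{L^1}$, so the bounds on $r^*$ follow from (a) and slow variation.
\end{proof}

\subsection{The area estimate}

\begin{lemma}\label{lem:area}
Let $\nu\le\nu_0$. Let $Z=(z,y)$ and $\hat Z=(\hat z,\hat y)$ be waves with scalar components, for the same $\cK$, with sources $g$ and $\hat g$. Then
\[
\int_\Sigma\int_\Sigma e^{-2c|X-X'|}|z\wedge\hat z|\,dX\,dX'\le C\|g\|_{L^1}\|\hat g\|_{L^1}.
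\]
\end{lemma}

\begin{proof}
Consider the $2\times2$ matrix
\[
\mathcal F(X,X')=Z(X)\otimes\hat Z(X')-\hat Z(X)\otimes Z(X').
\]
It has $z\wedge\hat z$ as an entry, and $|\mathcal F(X,X')|=|\mathcal F(X',X)|$. For fixed $X'$, the two rows of $\mathcal F(\cdot,X')$ form a wave with source $g_{X'}=|\hat Z(X')|g+|Z(X')|\hat g$. We mark the associated quantities with the subscript $X'$. The matrix $\mathcal F(X',X')$ is antisymmetric, so its two rows have equal length. Lemma \ref{lem:length}(a) then gives
\[
a(X'):=\sup_Xe^{-c|X-X'|}|\mathcal F(X,X')|\le C\dd_{X'}(X').
\]
It suffices to bound $\int_\Sigma a$. If $t'<t_0<t'+2$, then by Lemma \ref{lem:length}(b) and the slow variation of $\dd_{X'}$,
\[
\int_{-\infty}^Te^{-c|t-t_0|/2}N_{X'}'(t)\,dt+\frac1Ca(X')\le C\int_\Sigma e^{-c|t-t_0|/2}g_{X'}.
\]
Multiply by $m(t_0-t')$ and integrate over $X'\in\Sigma$ and $t_0<T$. By Lemma \ref{lem:length}(c), the right side becomes at most $C\|g\|_{L^1}\|\hat g\|_{L^1}$. The first term becomes
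\begin{gather*}
\iint_{t,t_0<T}e^{-c|t-t_0|/2}\,\pa_t\widetilde N(t,t_0)\,dt\,dt_0,\\
\widetilde N(t,t_0):=\int_\Sigma\int_\Sigma m(t-t'')m(t_0-t')|\mathcal F(X'',X')|\,dX''dX'.
\end{gather*}
Since $\widetilde N$ is symmetric, this equals $\frac12\iint(\pa_t+\pa_{t_0})\big(e^{-c|t-t_0|/2}\widetilde N\big)$. It is nonnegative, because $\widetilde N\ge0$ and $\widetilde N$ vanishes when either time is large and negative. This bounds the integral of $a$ over $t'<T-1$. On the remaining strip we use $a\le|\hat Z|\sup|Z|+|Z|\sup|\hat Z|$ and Lemma \ref{lem:length}(c).
\end{proof}

\section{Decomposition into scalar waves}\label{sec:dec}

From now on $f$ satisfies the hypotheses of Proposition \ref{prop:apriori}, and $u$ denotes an $\R^n$-valued function.

\subsection{The flux operator}
By \eqref{boot}, $\tn{b}_{\ell^\infty}+\|b_x\|_{L^\infty}\le C\beta$. Thus $I-Sb$ is invertible by a Neumann series, in $\mathfrak B_\eta$ and in the cell norms of Section \ref{ss:spaces}, with or without weights. Define
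\[
\Psi=(I-Sb)^{-1}\cC\varphi,\qquad\bA=A^\sharp+(\sfq-A^\sharp\pi)\Psi.
\]
For $b=0$ the operator $\bA$ reduces to $\bA_0$. By Lemma \ref{lem:symb}(1), $\Psi$ is smoothing:
\begin{equation}\label{smooth}
\tn{\Psi u}\le C\|u\|
\end{equation}
in the $\ell^1$, $\ell^\infty$ and row norms, with any weight whose logarithm is $\frac\eta2$-Lipschitz.

Let $Y$ solve \eqref{lin} with $\|Y\|_{\ell^\infty}<\infty$, and let $u=\pi Y$. Adding $\chi\iota u$ to both sides and applying $R$ gives $Y=SbY+\cC\varphi u+Rg$. With $Y^g=(I-Sb)^{-1}Rg$ we obtain
\begin{equation}\label{rep}
Y=\Psi u+Y^g,\qquad\sfq Y=\bA u+(\sfq-A^\sharp\pi)Y^g,\qquad u_t+\sfq Y_x=\sfp g.
\end{equation}
So $\bA u$ is the flux of $u$, up to an initial layer.

We call $K\in\mathfrak B_\eta$ \emph{adapted} if there is a multiplier $K_0$, bounded on $\Omega_\eta$, such that
\begin{gather}
\|K-K_0\|_\eta+\|\pa_x(K-K_0)\|_\eta\le C\beta,\label{ad1}\\
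\|\omega_Q^2[\pa_e,K]u\|_{L^2}\le C\|\pa_ef\|_{(Q)}\|u\|_{(Q)}\label{ad2}
\end{gather}
for all $Q$, all unit vectors $e\in\R^2$ and all $u\in H^1(\Sigma)$ vanishing for $t<-1$. Condition \eqref{ad2} expresses that $K$ depends on $(t,x)$ only through $f$. It implies that the commutator is bounded in $L^2$ and in $\ell^1$.

\begin{lemma}\label{lem:adapt}
The operator $\bA$ is adapted, with multiplier $\bA_0$. Sums and products of adapted operators are adapted. So is $K^{-1}$, if $K$ is adapted, $K_0^{-1}$ is bounded on $\Omega_\eta$ and $\beta$ is small.
\end{lemma}

\begin{proof}
We have
\begin{gather*}
\Psi-\cC\varphi=Sb\Psi,\qquad\pa_x\Psi=(I-Sb)^{-1}(\pa_x\cC\varphi+Sb_x\Psi),\\
[\pa_e,\Psi]=(I-Sb)^{-1}S(\pa_eb)\Psi.
\end{gather*}
The first two identities give \eqref{ad1}. The third gives \eqref{ad2}, because $|\pa_eb|\le C|\pa_ef|$ and $\|\omega_Q\Psi u\|_{L^\infty}\le C\|u\|_{(Q)}$ by \eqref{smooth}.

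For products and inverses, \eqref{ad1} follows from
\[
K\hat K-K_0\hat K_0=(K-K_0)\hat K+K_0(\hat K-\hat K_0),\qquad K^{-1}-K_0^{-1}=-K_0^{-1}(K-K_0)K^{-1},
\]
since $\pa_x$ commutes with multipliers. Condition \eqref{ad2} follows from the Leibniz rule, since all the factors are bounded for the weights $\omega_Q$ and $\omega_Q^2$. For $K^{-1}$ we apply it to each term of the Neumann series around $K_0^{-1}$.
\end{proof}

\subsection{Exact diagonalization}\label{ss:diag}
Let $P_i$ be the coordinate projections of $\R^n$. Take circles centered at the $a_i$ that bound disjoint discs, and set
\[
\mathbf P_i=\frac1{2\pi i}\oint_{a_i}(\zeta-\bA)^{-1}d\zeta,\qquad\bL=\sum_iP_i\mathbf P_i.
\]
Choose $\varsigma$ small in terms of $A$. For small $\beta$, the spectrum of $\bA$ in $\mathfrak B_\eta$ then lies inside the circles, and $\|\bL-I\|_\eta\le\frac12$. The $\mathbf P_i$ are real, commute with $\bA$ and satisfy $\mathbf P_i\mathbf P_k=\delta_{ik}\mathbf P_i$. Hence $\bL\mathbf P_i=P_i\bL$, so $\bL\bA\bL^{-1}$ commutes with each $P_i$. That is,
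\[
\bL\bA\bL^{-1}=\operatorname{diag}(J_1,\dots,J_n).
\]
By Lemma \ref{lem:adapt}, applied uniformly on the circles, the operators $\bL$, $\bL^{-1}$ and $J_i$ are adapted. The multiplier attached to $J_i$ is the eigenvalue $J_i^0$ of $\bA_0$.

For $u$ with $u,u_t,u_x\in\ell^1$, define the finite quantity
\[
\cE(u)=\|u_t+\pa_x\bA u\|_{\ell^1}+\sum_Q\Lambda_Q(u),\qquad\Lambda_Q(u)=\|f_t\otimes u+f_x\otimes\bA u\|_{(Q)}.
\]

\begin{lemma}\label{lem:source}
We have $\cE(\bA u)\le C\cE(u)$. If $z_i=(\bL u)_i$, then both $w=z_i$ and $w=J_iz_i$ satisfy
\[
\|w_t+\pa_xJ_iw\|_{\ell^1}\le C\cE(u).
\]
\end{lemma}

\begin{proof}
For adapted $K$,
\[
\pa_tKu+\pa_xK\bA u=K(u_t+\pa_x\bA u)+[\pa_t,K]u+[\pa_x,K]\bA u.
\]
Given $Q$, choose an orthonormal basis $e_1,e_2$ of $\R^2$ such that $\pa_{e_1}f$ and $\pa_{e_2}f$ are orthogonal for $\|\cdot\|_{(Q)}$. Let $u_k=e_k\cdot(u,\bA u)$. Then
\[
[\pa_t,K]u+[\pa_x,K]\bA u=\sum_{k=1}^2[\pa_{e_k},K]u_k,\qquad\Lambda_Q(u)^2=\sum_{k=1}^2\|\pa_{e_k}f\|_{(Q)}^2\|u_k\|_{(Q)}^2.
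\]
By \eqref{ad2}, the first sum has norm at most $C\Lambda_Q(u)$ in $L^2(Q)$. Thus
\[
\|\pa_tKu+\pa_xK\bA u\|_{\ell^1}\le C\cE(u).
\]
Take $K=\bL$, $\bL\bA$ and $\bA$. Finally, $\Lambda_Q(\bA u)\le C\Lambda_Q(u)$, as one sees by applying $\bA$ in the second variable.
\end{proof}

\subsection{Reduction to the heat equation}
For small $\alpha>0$, the variables of the $i$-th family are
\[
\bar t=d_i\alpha^2t,\qquad\bar x=\alpha(x-a_it).
\]
Let $|X|_i=|(\bar t,\bar x)|$. We take $\alpha$ so small that $|X|_i\le\eta|X|/32$. Constants written $C_\alpha$ may depend on $\alpha$.

\begin{lemma}\label{lem:reduce}
There exists $c\in(0,1]$ such that the following holds for all small $\alpha$, if $\beta$ is small in terms of $\alpha$. For each $i$ there are operators $\cK_i$ and $\cT_i$ such that $\cK_i$ satisfies \eqref{kernel} in the variables $(\bar t,\bar x)$ with $\nu\le\nu_0$, and
\begin{equation}\label{tau}
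\cT_iw=\int_\Sigma\tau_X\,w(X)\,dX,\qquad\|\tau_X\|_Q\le C_\alpha e^{-4c|X-X_Q|_i}.
\end{equation}
For each $u$ there is a wave $Z_i=(z_i^\flat,y_i^\flat)$ for $\cK_i$, with a source $g_i$, such that
\begin{equation}\label{red}
\|g_i\|_{L^1}+\|(\bL u)_i-\cT_iz_i^\flat\|_{\ell^1}\le C_\alpha\cE(u).
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $i$ and write $\pa=\pa_{\bar x}$. Let $\bar J=(J-a)/(d\alpha)$, $z=(\bL u)_i$ and $y=\bar Jz$. By Lemma \ref{lem:source}, both $w=z$ and $w=y$ satisfy
\begin{equation}\label{sc}
w_{\bar t}+\pa\bar Jw=g_w,\qquad\|g_w\|_{\ell^1}\le C_\alpha\cE(u).
\end{equation}
The dual variables are related by $\xi=\alpha\bar\xi$ and $\lambda=d\alpha^2\bar\lambda-ia\alpha\bar\xi$. We have $\bar J=\bar J_0+\bar J_1$, where
\[
\bar J_0=-\frac{i\bar\xi\,n(\lambda,\xi)}{d(1+\alpha^2\bar\xi^2)}.
\]
By \eqref{ad1}, $\bar J_1$ and $\pa\bar J_1$ have norm at most $C_\alpha\beta$ in the algebra $\mathfrak B_{5c}$ of the new variables.

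\step{A filter} Let $P=\bar\lambda+i\bar\xi\bar J_0+e^{-\bar\xi^2}$, and write $\bar\xi=\xi_1+i\xi_2$ with $|\xi_2|\le1$. The function $\bar\xi(1+\alpha^2\bar\xi^2)^{-1/2}$ is Lipschitz, uniformly in small $\alpha$. Since $n$ is bounded and $\inf\Re n>0$,
\[
\Re\big(i\bar\xi\bar J_0+e^{-\bar\xi^2}\big)\ge\frac{\xi_1^2}{C(1+\xi_1^2)}+e^{-\xi_1^2}-C|\xi_2|.
\]
Hence there is $c>0$, independent of $\alpha$, such that $\Re P\ge c$ for $(\bar\lambda,\bar\xi)\in\Omega_{5c}$. Put $\Phi=e^{-\bar\xi^2}/P$. On $\Omega_{5c}$ we have
\[
|\Phi|\le\frac{C\la\bar\xi\ra^2e^{-\xi_1^2}}{1+|\bar\lambda|},\qquad|\bar J_0+i\bar\xi|\le C\la\bar\xi\ra^2\big(\alpha+\min(1,\alpha^2|\bar\lambda|)\big).
\]
The first bound uses $|\bar\lambda|\le|P|+C\la\bar\xi\ra^2$, and the second uses $n(0,0)=d$. Multiply the kernels of $\pa^k\Phi$ and $\pa^k\Phi(\bar J_0+\pa)$ by $e^{\zeta\cdot(\bar t,\bar x)}$, with $|\zeta|\le4c$. By Plancherel's theorem, the products have $L^2$ norms at most $C_k$ and $C_k\alpha$, respectively.

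\step{The operators} Equation \eqref{sc} says that $w=\Phi w+P^{-1}(g_w-\pa\bar J_1w)$. We substitute this identity once into the term $\Phi w$ and solve for $w$. With $w^\flat=\Phi w$, this gives
\begin{equation}\label{rec}
w=\Theta\Phi w^\flat+\Theta(I+\Phi)P^{-1}g_w,\qquad\Theta=\big(I+(I+\Phi)P^{-1}\pa\bar J_1\big)^{-1}.
\end{equation}
For small $\beta$, the norm of $\Theta$ in $\mathfrak B_{5c}$ is at most $2$. Set
\[
\cT=\Theta\Phi,\qquad\cK=\Phi(\bar J+\pa)\Theta\Phi=\big[\Phi(\bar J_0+\pa)\big]\Theta\Phi+\Phi\bar J_1\Theta\Phi.
\]
An $L^2$-bounded operator placed between two convolutions with $L^2$ kernels has a bounded kernel, by the Cauchy-Schwarz inequality. Applying this after conjugation by $e^{\zeta\cdot(\bar t,\bar x)}$ gives \eqref{kernel} with $\nu=C\alpha+C_\alpha\beta$, which we make smaller than $\nu_0$. In the same way, \eqref{tau} holds with $\tau_X$ equal to $\Theta$ applied to the kernel of $\Phi$ translated to $X$.

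\step{The wave} By \eqref{rec},
\[
\Phi\bar Jw=-\pa w^\flat+\cK w^\flat+\Phi(\bar J+\pa)\Theta(I+\Phi)P^{-1}g_w.
\]
The last term, its $\bar x$-derivative and $\Phi g_w$ are bounded pointwise by
\[
g(X)=C_\alpha\sum_Qe^{-c|X-X_Q|_i}\big(\|g_z\|_Q+\|g_y\|_Q\big).
\]
This function is slowly varying, and $\|g\|_{L^1}\le C_\alpha\cE(u)$. Applying $\Phi$ to \eqref{sc} shows that $(z^\flat,y^\flat)$ satisfies \eqref{wave}, after enlarging $C_\alpha$. It has the required regularity, because $z$, $y$ and their first derivatives lie in $\ell^1$. The second bound in \eqref{red} follows from \eqref{rec}.
\end{proof}

\section{Estimate on the wave interactions}\label{sec:int}

\subsection{A bilinear estimate}

\begin{lemma}\label{lem:bil}
If $\beta$ is small, then
\[
\|u\|_\row\le C\cE(u),\qquad\sum_Q\|u\wedge\hat u\|_{(Q)}\le C\cE(u)\cE(\hat u).
\]
\end{lemma}

\begin{proof}
Let $Z_i$ and $\hat Z_i$ be the waves of $u$ and $\hat u$. We regard the functions of Lemma \ref{lem:length} as functions of the original variables, and write $\cE=\cE(u)$, $\hat\cE=\cE(\hat u)$. By that lemma,
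\[
\pa_t\varrho_i+\pa_x(a_i\varrho_i+d_i\alpha j_i)=d_i\alpha^2\mathfrak e_i,\qquad|j_i|\le C(\varrho_i+\dd_i),
\]
where $C$ does not depend on $\alpha$. If $a_i>a_k$, then
\begin{align*}
\frac d{dt}\iint_{x<x'}\varrho_i(t,x)\hat\varrho_k(t,x')\,dx\,dx'
&\le-(a_i-a_k-C\alpha)\int\varrho_i\hat\varrho_k\,dx+C\int(\dd_i\hat\varrho_k+\varrho_i\hat\dd_k)\,dx\\
&\quad+C\|\mathfrak e_i(t)\|_{L^1}\|\hat\varrho_k(t)\|_{L^1}+C\|\varrho_i(t)\|_{L^1}\|\hat{\mathfrak e}_k(t)\|_{L^1}.
\end{align*}
The case $a_i<a_k$ is symmetric. We now fix $\alpha$ so that Lemma \ref{lem:reduce} applies and $C\alpha\le\frac12\min_{i\ne k}|a_i-a_k|$. From here on constants may depend on $\alpha$. Integrating in time and using Lemma \ref{lem:length}(a) and (c), we find
\begin{equation}\label{trans}
\int_\Sigma r_i^*\hat r_k^*\le C\cE\hat\cE,\qquad i\ne k.
\end{equation}

Let $w_i=\cT_iz_i^\flat$ and $\hat w_i=\cT_i\hat z_i^\flat$. By \eqref{tau}, $\|w_i\|_Q\le Cr_i^*(X)$ for $X\in Q$. So $\|w\|_\row\le C\cE$ by Lemma \ref{lem:length}(c). With \eqref{red} and the boundedness of $\bL^{-1}$, this proves the first estimate.

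For the second, apply $\bL^{-1}$ in both variables, and note that
\[
\sum_Q\omega_Q(X)\omega_Q(X')\le Ce^{-\eta|X-X'|/8}.
\]
By \eqref{red} and the first estimate, replacing $\bL u,\bL\hat u$ by $w,\hat w$ costs at most $C\cE\hat\cE$. It remains to bound
\[
\sum_{i,k}\sum_{Q,Q'}e^{-\eta|X_Q-X_{Q'}|/8}\|w_i\otimes\hat w_k-\hat w_i\otimes w_k\|_{L^2(Q\times Q')}.
\]
The terms with $i\ne k$ are at most $C\cE\hat\cE$, by slow variation and \eqref{trans}. For $i=k$, the function inside the norm is $(\cT_i\otimes\cT_i)(z_i^\flat\wedge\hat z_i^\flat)$. By \eqref{tau} and $e^{-\eta|X|/8}\le e^{-2c|X|_i}$, these terms add up to at most
\[
C\sum_i\int_\Sigma\int_\Sigma e^{-2c|X-X'|_i}|z_i^\flat\wedge\hat z_i^\flat|\,dX\,dX'.
\]
Lemma \ref{lem:area} bounds this by $C\cE\hat\cE$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}
Let $U=\pi f$ and $V=U_x$. Denote by $\mathcal O$ any function with $\|\mathcal O\|_Q\le C\delta_he^{-\eta t_Q/2}$. Operators in $\mathfrak B_\eta$ preserve this class. Moreover $\|\mathcal O\|_{(Q)}\le C\delta_he^{-\eta t_Q/8}$, so for every $w$
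\begin{equation}\label{layer}
\sum_Q\|\mathcal O\|_{(Q)}\|w\|_{(Q)}\le C\delta_h\|w\|_\row.
\end{equation}
The functions $f_x$ and $f_t$ solve \eqref{lin} with sources $h_x$ and $h_t$, and in both cases $Y^g=\mathcal O$. Hence \eqref{rep} and $U_t=\sfp h-\sfq f_x$ give
\begin{equation}\label{key}
f_x=\Psi V+\mathcal O,\qquad\pi f_t=-\bA V+\mathcal O,\qquad f_t=-\Psi\bA V+\mathcal O.
\end{equation}

\step{Step 1} Let $Y$ solve \eqref{lin} with $\tn{Y}_{\ell^1}<\infty$, and let $u=\pi Y$. We have $\tn{Y^g}_{\ell^1}\le C\tn{g}^+_{\ell^1}$. So \eqref{rep}, \eqref{smooth} and Lemma \ref{lem:bil} give
\begin{equation}\label{s1}
\|u_t+\pa_x\bA u\|_{\ell^1}\le C\tn{g}^+_{\ell^1},\qquad\tn{Y}_\row\le C\cE(u)+C\tn{g}^+_{\ell^1}.
\end{equation}
By \eqref{key},
\[
f_t\otimes V+f_x\otimes\bA V=(I\otimes\pi)(f_t\wedge f_x)+f_x\otimes\mathcal O.
\]
Using \eqref{s1} for $Y=f_x$, together with \eqref{layer} and \eqref{boot}, we get $\cE(V)\le C\beta$. Then $\cE(\bA V)\le C\beta$ by Lemma \ref{lem:source}.

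\step{Step 2} Again by \eqref{key},
\begin{gather*}
f_t\otimes u+f_x\otimes\bA u=(\Psi\otimes I)(V\otimes\bA u-\bA V\otimes u)+\mathcal O\otimes u+\mathcal O\otimes\bA u,\\
V\otimes\bA u-\bA V\otimes u=(I\otimes\bA)(V\wedge u)+u\wedge\bA V.
\end{gather*}
Lemma \ref{lem:bil} and \eqref{layer} yield
\[
\sum_Q\Lambda_Q(u)\le C\big(\cE(V)+\cE(\bA V)+\delta_h\big)\cE(u)\le C\beta\cE(u).
\]
Since $\cE(u)$ is finite, for small $\beta$ we conclude that $\cE(u)\le C\tn{g}^+_{\ell^1}$. With \eqref{s1} this proves \eqref{linest}.

\step{Step 3} The case $Y=f_x$ gives
\[
\tn{f_x}_\row+\cE(V)+\cE(\bA V)\le C\delta_h.
\]
Then \eqref{ft} follows from \eqref{key}. Also,
\[
f_t\wedge f_x=(\Psi\otimes\Psi)(V\wedge\bA V)-\Psi\bA V\wedge\mathcal O+\mathcal O\wedge f_x,
\]
so $\cI(f)\le C\delta_h^2$ by Lemma \ref{lem:bil} and \eqref{layer}.

Finally, $U(t)-\int_{-1}^t\sfp h=-\int_{-1}^t\sfq f_x$ is integrable in $x$. Hence $\inf_x|U(t,x)|\le C\delta_h$, and the bound on $U_x$ gives $\sup|U|\le C\delta_h$. By \eqref{slave}, $\tn{f}_{\ell^\infty}\le C\beta\tn{f}_{\ell^\infty}+C\delta_h$. This completes the proof of \eqref{apriori}. The constants were chosen in the order $\varsigma,\eta,c,\nu_0,\alpha,\beta$, and none of them depends on $T$. \qed

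\appendix

\section{Proof of Lemma \ref{lem:H}}\label{app:H}

\subsection{The Boltzmann equation}
In the orthonormal basis $(1,\bv_1,(|\bv|^2-3)/\sqrt6)\mm^{1/2}$, the operator $\Pi\bv_1\Pi$ is tridiagonal, with zero diagonal and off-diagonal entries $1$ and $\sqrt{2/3}$. Its eigenvalues $a_i$ are $0$ and $\pm\sqrt{5/3}$. Let $\phi_i$ be orthonormal eigenvectors, $\sfp g=(\la g,\phi_i\ra)_i$ and $\iota U=\sum U_i\phi_i$. Then (H1) holds with $n=3$ and $\iota\sfp=\Pi$.

Let $\Pi^\perp=I-\Pi$. For $(\lambda,\xi)\in\Omega_{\eta_0}$ and $f=\Pi^\perp f$, \eqref{coer} gives
\[
\Re\la\sM f,f\ra\ge(c_L-2\eta_0)|f|_1^2.
\]
For small $\eta_0$, the Lax-Milgram theorem shows that $\cS=(\Pi^\perp\sM\Pi^\perp)^{-1}\Pi^\perp$ is holomorphic and uniformly bounded from $L^2_{-1}$ to $L^2_1$. Then $\cC=\iota-i\xi\cS\bv_1\iota$ and $B=\sfp\bv_1\cS\bv_1\iota$. Since $\Pi^\perp\bv_1\phi_i=(\bv_1-a_i)\phi_i\ne0$,
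\[
d_i=\la L^{-1}\Pi^\perp\bv_1\phi_i,\Pi^\perp\bv_1\phi_i\ra>0.
\]
This is (H2).

Let $\sM f=g$, with $\Re\lambda\ge0$, $\xi$ real and $|\xi|\ge r>0$. By \eqref{coer}, $c_L|\Pi^\perp f|_1^2\le|g|_{-1}|f|_1$. Put $w=(\lambda+i\xi\bv_1)\Pi f$. By homogeneity and compactness in finite dimensions, both $|w|_0$ and $|w|_1$ are comparable to $(|\lambda|+|\xi|)|\Pi f|_1$. Pairing $w=g-\sM\Pi^\perp f$ with $w$ gives
\[
(|\lambda|+|\xi|)|\Pi f|_1\le C|g|_{-1}+C(1+|\lambda|+|\xi|)|\Pi^\perp f|_1.
\]
The two inequalities imply $|f|_1\le C_r|g|_{-1}$. In particular $\sM$ is injective. By \eqref{schur}, the matrix $\lambda+i\xi\cA$ is then invertible, and so is $\sM$. Moving $\lambda$ and $\xi$ by at most $\eta_0$ changes $\sM$ by at most $2\eta_0$ in norm. After decreasing $\eta_0$, the inverse is therefore uniformly bounded on $\Omega_{\eta_0}\cap\{|\Re\xi|\ge1\}$. This is (H3).

\subsection{The NSK system}
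Let $\sfp$ be the projection onto the first two coordinates and $\iota$ the inclusion. The last four equations of \eqref{aug} determine $w_1,\dots,w_4$, so $\cC$ and $\cS$ are polynomials in $\xi$. With $c_*^2=-p'(v_*)$, $\mu_*=\mu/v_*$ and $\kappa_*=\kappa/v_*^5$,
\[
\cA=\begin{pmatrix}0&-1\\-c_*^2-\kappa_*\xi^2&-i\mu_*\xi\end{pmatrix},\qquad
\mathcal D:=\det(\lambda+i\xi\cA)=\lambda^2+\mu_*\xi^2\lambda+\kappa_*\xi^4+c_*^2\xi^2.
\]
After passing to an eigenbasis of $\cA|_{\xi=0}$, we have $a_i=\pm c_*$ and $d_i=\mu_*/2$. This gives (H1) and (H2).

For real $\xi\ne0$ the roots of $\mathcal D$ have negative real part. The principal part of $\mathcal D$ is $(\lambda+\mu_+\xi^2)(\lambda+\mu_-\xi^2)$ with $\Re\mu_\pm>0$. Hence $|\mathcal D|\ge C^{-1}(|\lambda|+|\xi|^2)^2$ on $\Omega_1$ when $|\Re\xi|$ is large, and $\sM^{-1}$ grows at most polynomially in $\xi$ there. For a unit source in $\cG_0$, \eqref{schur} gives the first two components $(v,u)=-i\xi(i\xi,\lambda)/\mathcal D$. So $\xi^2v$ and $\xi u$ are bounded, and hence so are all six components. This is (H3). \qed

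\section{Proof of Lemma \ref{lem:symb}}\label{app:symb}

Fix $\ell_0\ge1$ so that $|A^\sharp-A|\le\varsigma/4$ for real $\xi$. We first work on the set where $\Re\lambda\ge0$ and $\xi$ is real, with constants independent of $\ell$.

\step{Bounds on $\varphi$} By Cauchy's estimates, for $|\xi|\le1$ the matrix $B$ is bounded and Lipschitz, uniformly in $\lambda$. So for small $\xi$ the matrix $\cA$ has bounded eigenprojections and eigenvalues
\[
\tilde a_i=a_i-id_i\xi+O\big(|\xi|\min(1,|\lambda|+|\xi|)\big).
\]
If $|\lambda|,|\xi|\le r_1$ with $r_1$ small, then $\Re(\lambda+i\xi\tilde a_i)\ge0$. If $|\lambda|\ge r_1$ and $|\xi|\le r_0\ll r_1$, then $|\xi\tilde a_i|\le\frac12|\lambda+\chi|$. In both cases $|\lambda+\chi+i\xi\tilde a_i|\ge\chi/2$. Thus $|\varphi|\le C$ for $|\xi|\le r_0$.

For $|\xi|\ge r>0$ we have $|(\lambda+i\xi\cA)^{-1}|\le C_r\la\xi\ra^{k_0}$. Indeed, for large $\xi$ this inverse is $\pi\sM^{-1}\iota$; for bounded $\xi$ and large $\lambda$ the bound is clear; and on the remaining compact set it follows from (H3). Hence $|\varphi|\le2C_r\la\xi\ra^{k_0}\chi$ for $|\xi|\ge r$, once $\ell$ is large. Since $r$ is arbitrary and $\lambda\varphi=\chi-(\chi+i\xi\cA)\varphi$, we conclude that for every $k$
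\begin{equation}\label{phi}
\sup|\varphi|\le C,\qquad\sup\,(|\lambda|+|\xi|)\la\xi\ra^k|\varphi|\to0\quad\text{as }\ell\to\infty.
\end{equation}

\step{The eigenvalues of $\bA_0$} Let $K=(\cA-A^\sharp)\varphi$. Then $|K|\le C|\xi|\la\xi\ra^{k_0}|\varphi|$, which tends to zero uniformly. For $|\xi|\le1$, the diagonal entries of $\cA-A^\sharp$ are $O(|\xi|(|\lambda|+|\xi|))$. The off-diagonal entries of $\varphi$ are $O(|\xi||\varphi|)$ there, because $\varphi$ commutes with $\cA=A+O(|\xi|)$. Since $A^\sharp$ is diagonal with separated entries, for all real $\xi$
\[
J_i^0-A^\sharp_{ii}=K_{ii}+O(|K|^2)=O\big(|\xi|(|\lambda|+|\xi|)\la\xi\ra^{2k_0}|\varphi|\big).
\]
Consequently
\[
n_i=\frac{d_i(1+\xi^2)}{1+\ell_0^2\xi^2}+O\big((|\lambda|+|\xi|)\la\xi\ra^{2k_0+2}|\varphi|\big),
\]
and $n_i(0,0)=d_i$. By \eqref{phi} we can fix $\ell$ so large that $\Re n_i\ge d_i/(2\ell_0^2)$ and $|\bA_0-A|\le\varsigma/2$.

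\step{Extension to $\Omega_\eta$} With $\ell$ fixed and $\eta$ small, $\lambda+\chi+i\xi\cA$ is invertible on $\Omega_\eta$, with inverse $O(\la\xi\ra^{k_0})$. For large $|\Re\xi|$ this follows from (H3) and the decay of $\chi$. For bounded $\xi$ and large $\lambda$ it is clear. On the remaining bounded set it follows by continuity from the real case. Now \eqref{schur} and the formula for $\lambda\varphi$ give the bounds on $R$ and $\varphi$. For large $|\Re\xi|$ we have $R=\sM^{-1}-\cC\varphi\,\pi\sM^{-1}$, so $S$ is bounded by (H3). This proves (1).

A bounded holomorphic function on $\Omega_\eta$ is Lipschitz on $\Omega_{\eta/2}$. So after decreasing $\eta$ we have $|\bA_0-A|\le\varsigma$ on $\Omega_\eta$. Then $J_i^0-a_i$ is holomorphic, vanishes at $\xi=0$, and is $O(|\bA_0-A|)=O(\la\xi\ra^{-1})$. Hence $n_i$ is bounded and holomorphic. Decreasing $\eta$ once more gives $\inf\Re n_i>0$. This proves (2). \qed

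\begin{thebibliography}{99}
\bibitem{AOT} A. Azouani, E. Olson and E. S. Titi, \emph{Continuous data assimilation using general interpolant observables}, J. Nonlinear Sci. 24 (2014).
\bibitem{Bi} S. Bianchini, \emph{Hyperbolic limit of the Jin-Xin relaxation model}, Comm. Pure Appl. Math. 59 (2006).
\bibitem{BB} S. Bianchini and A. Bressan, \emph{Vanishing viscosity solutions of nonlinear hyperbolic systems}, Ann. of Math. 161 (2005).
\bibitem{Br} A. Bressan, \emph{Hyperbolic Systems of Conservation Laws: The One-Dimensional Cauchy Problem}, Oxford University Press, 2000.
\bibitem{BG} A. Bressan and G. Guerra, \emph{Unique solutions to hyperbolic conservation laws with a strictly convex entropy}, J. Differential Equations (2024); arXiv:2305.10737.
\bibitem{C} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. 33 (1980).
\bibitem{CN} R. E. Caflisch and B. Nicolaenko, \emph{Shock profile solutions of the Boltzmann equation}, Comm. Math. Phys. 86 (1982).
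\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.
\bibitem{CKV} G. Chen, M.-J. Kang and A. F. Vasseur, \emph{From Navier-Stokes to BV solutions of the barotropic Euler equations}, arXiv:2401.09305.
\bibitem{CT} J. M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973).
\bibitem{EKK} N. Eun, M.-J. Kang and J. Kim, \emph{Contraction of viscous-dispersive shocks: Zero viscosity-capillarity limits}, arXiv:2602.13788.
\bibitem{G} J. Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. 18 (1965).
\bibitem{GK} A. N. Gorban and I. Karlin, \emph{Hilbert's 6th problem: exact and approximate hydrodynamic manifolds for kinetic equations}, Bull. Amer. Math. Soc. 51 (2014).
\bibitem{HKKL} S. Han, M.-J. Kang, J. Kim and H. Lee, \emph{Long-time behavior towards viscous-dispersive shock for Navier-Stokes equations of Korteweg type}, J. Differential Equations 426 (2025), 317--387.
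\bibitem{HJ} B. Haspot and A. Jana, \emph{Vanishing viscosity limit for $n\times n$ hyperbolic system of conservation laws in 1-d with nonlinear viscosity: Part-I Uniform BV estimates}, arXiv:2512.15620.
\bibitem{HWWY} F. Huang, Y. Wang, Y. Wang and T. Yang, \emph{The limit of the Boltzmann equation to the Euler equations for Riemann problems}, SIAM J. Math. Anal. 45 (2013).
\bibitem{LY} T.-P. Liu and S.-H. Yu, \emph{Boltzmann equation: micro-macro decompositions and positivity of shock profiles}, Comm. Math. Phys. 246 (2004).
\bibitem{N} T. Nishida, \emph{Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation}, Comm. Math. Phys. 61 (1978).
\bibitem{S} M. Slemrod, \emph{Hilbert's sixth problem and the failure of the Boltzmann to Euler limit}, Phil. Trans. R. Soc. A 376 (2018).
\bibitem{Y} S.-H. Yu, \emph{Hydrodynamic limits with shock waves of the Boltzmann equation}, Comm. Pure Appl. Math. 58 (2005).
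\end{thebibliography}

\end{document}
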